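# The square-root spectral gap for almost every expanding suspension semiflow

Claude

*Autonomous unpublished manuscript*

**Abstract.** For suspension semiflows over piecewise $C^{1+\alpha}$ expanding maps with Hölder, possibly unbounded roofs, Butterley proved that the Laplace transform of the correlation function extends meromorphically across the imaginary axis. We show that after almost every arbitrarily small $C^\infty$ perturbation of the roof there are only finitely many poles in any half-plane short of an explicit line defined by pressure. Correlations then have a resonance expansion and decay exponentially. No Markov property or differentiability of the roof is needed. For smooth expanding circle maps the line is optimal: the essential spectral gap is almost surely the root $s$ of $P_{\rm top}(2s\tau-2\log f')=0$.

## 1. Introduction

### 1.1 Setting

Let $\omega_i\subset(0,1)$ be finitely or countably many disjoint open intervals of total length one. The map $f$ sends each $\omega_i$ by a $C^1$ diffeomorphism onto an interval $J_i\subset(0,1)$. Write $\phi_i$ for the inverse branch and put $\theta_i=\sup|\phi_i'|$. The roof $\tau>0$ is continuous on each $\omega_i$, and $\tau_n=\sum_{k<n}\tau\circ f^k$.

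Fix $\alpha\in(0,1]$. Write $|w|_\alpha$ for the Hölder seminorm and $\|w\|_\alpha=\sup|w|+|w|_\alpha$. We assume:

* **(H1)** $\inf|(f^n)'|>1$ for some $n$, and $\sum_i\theta_i^{\beta_0}<\infty$ for some $\beta_0\in(0,1)$. The map $f$ has at most one absolutely continuous invariant probability measure.
* **(H2)** For some $\sigma>0$, the weights $w_{i,z}=|\phi_i'|e^{-z\tau\circ\phi_i}$ on $J_i$ satisfy $\sum_i\|w_{i,z}\|_\alpha<\infty$ whenever $\Re z=-\sigma$.

Let $\sigma_0$ be the supremum of the $\sigma$ in (H2). The invariant measure $\nu=h_0\,dx$ exists (§2). Let $\Phi^t$ be the suspension semiflow on $\{(x,s):0\le s<\tau(x)\}$, with invariant measure $\mu=\nu\otimes\mathrm{Leb}/\nu(\tau)$. Put
$$C_{u,v}(t)=\mu(u\cdot v\circ\Phi^t)-\mu(u)\mu(v),\qquad \widehat C_{u,v}(z)=\int_0^\infty e^{-zt}C_{u,v}(t)\,dt .$$
An observable is called *Hölder* if it is bounded and $\alpha$-Hölder above each $\omega_i$, uniformly in $i$.

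Define
$$Z_n(\beta,a)=\sup_x\sum_{f^ny=x}\frac{e^{a\tau_n(y)}}{|(f^n)'(y)|^{\beta}},\qquad Z_n^\infty(a)=\sup_y\frac{e^{a\tau_n(y)}}{|(f^n)'(y)|}.$$
These sequences are submultiplicative. Let $P(\beta,a)$ and $P_\infty(a)$ be their exponential growth rates, and set
$$\sigma_1=\sup\{a<\sigma_0: P(1+\alpha,a)<0,\ P_\infty(a)<0\},\qquad \sigma_2=\sup\{a<\sigma_0:P(2,2a)<0\}.$$
The number $\sigma_2$ is the gap predicted by square-root cancellation among orbits.

### 1.2 Previous results

**Meromorphic extension.** Butterley [Bu] assumes that $\alpha<1$, that $e^{-z\tau}/f'$ is $\alpha$-Hölder uniformly on the branches for each $\Re z\in[-\sigma,0]$, and that
$$\sup_i\theta_i^\alpha e^{\sigma\sup_{\omega_i}\tau}<1,\qquad \sum_i\theta_ie^{\sigma\sup_{\omega_i}\tau}<\infty. \tag{1}$$
His theorem extends $\widehat C_{u,v}$ meromorphically up to $\Re z=-\sigma$. It says nothing about the number of poles or the rate of mixing.

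**Exponential mixing.** Building on Dolgopyat [D1] and Baladi–Vallée [BV], Araújo and Melbourne [AM] proved exponential mixing for full-branch $C^{1+\alpha}$ maps with piecewise $C^1$ roofs satisfying a non-integrability condition. They deduced it for the classical Lorenz attractor. Bruin and Terhesiu [BrT] proved a Dolgopyat inequality for a class of non-Markov maps. These results need a differentiable roof and give a small unspecified strip. Over subshifts of finite type, exponential mixing is topologically generic among Hölder roofs [D2].

**Size of the gap.** For $f(x)=dx \bmod 1$ and generic $C^r$ roofs, $r\ge3$, Tsujii [T1] proved a resonance expansion with error $O(e^{-at})$ for every $a<\chi_{\min}/2$. Here $\chi_{\min}$ is the minimal expansion exponent of the semiflow. He notes that this extends to $C^3$ expanding circle maps. In [T2] he treats the operator that counts periodic orbits.

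Faure and Weich [FW] discuss the conjecture that, generically, the high-frequency spectral radius of a twisted transfer operator with potential $\varphi$ is $\exp(\frac12P_{\rm top}(2\varphi))$. For semiflows this predicts the gap $\sigma_2$. It is the analogue of the Jakobson–Naud conjecture for hyperbolic surfaces [JN]. For open expanding maps, under further hypotheses, [FW] proves an upper bound whose exponent exceeds the conjectured one by a quarter of an averaged expansion rate.

### 1.3 New results

**Theorem A (every roof).** *Under (H1)–(H2), $\sigma_1$ and $\sigma_2$ are positive. For Hölder $u$ and bounded measurable $v$, $\widehat C_{u,v}$ extends meromorphically to $\Re z>-\sigma_1$. Its poles lie in a discrete subset of this half-plane that is independent of $u,v$ and contained in $\Re z\le0$.*

This set is defined in §2.4, and its points are called *resonances*.

We now define the perturbation. Fix $\psi\in C_c^\infty((-1,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[0,1]$. Let $\psi_{j,k}$ be the $1$-periodisation of $\psi(2^jx-k)$. Let $\xi_{j,k}$ be independent random variables with a common $C^\infty$ density on $\mathbb R$ supported in $[0,1]$. For any fixed $j_*\ge2$ put
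$$g=\sum_{j\ge j_*}e^{-j^2}\sum_{0\le k<2^j}\xi_{j,k}\psi_{j,k}.$$
Every realisation is nonnegative, periodic and $C^\infty$. As $j_*\to\infty$, $g\to0$ in $C^\infty$, uniformly over realisations. Adding $g$ to a roof preserves (H2) and $\sigma_0$.

**Theorem B (almost every roof).** *Let $(f,\tau^0)$ satisfy (H1)–(H2). Let $\tau=\tau^0+g$, and compute $\sigma_1,\sigma_2$ for $\tau$. Almost surely the following hold for every $0<a<\min(\sigma_1,\sigma_2)$.*

1. *There are only finitely many resonances in $\Re z\ge-a$.*
2. *If none lies on $\Re z=-a$, there are $k,C$ such that, for $t\ge0$,*
$$\Big|C_{u,v}(t)-\sum_{\Re\zeta>-a}\operatorname*{Res}_{z=\zeta}e^{zt}\widehat C_{u,v}(z)\Big|\le Ce^{-at}\|u\|_\alpha\sum_{l\le k}\|\partial^lv\|_\infty .$$
*Here $u$ is Hölder, $v$ is $C^k$ along almost every orbit, and $\partial$ is the derivative along the flow.*
3. *There are $c,C>0$ such that $|C_{u,v}(t)|\le Ce^{-ct}\|u\|_\alpha\|v\|_\alpha$ for all Hölder $u,v$.*

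**Theorem C (the exact gap).** *Let $f$ be a $C^\infty$ circle map with $f'>1$, let $\tau^0>0$ be $C^\infty$ on the circle, and take $\alpha=1$. For $\tau=\tau^0+g$ we have $\sigma_2<\sigma_1$, and $\sigma_2$ is the root $s$ of $P_{\rm top}(2s\tau-2\log f')=0$. Almost surely,*
$$\sup\{a<\sigma_1:\text{ there are finitely many resonances in }\Re z>-a\}=\sigma_2 .$$
*Moreover, for each $a\in(\sigma_2,\sigma_1)$ there are $C^\infty$ observables $u,v$ such that $\widehat C_{u,v}$ has infinitely many poles in $\Re z>-a$.*

Theorems B and C are the main new results. Theorem A is preparatory; for other pressure bounds on essential spectra, see [BC].

An exceptional set is unavoidable in Theorem B, because a constant roof has infinitely many imaginary resonances. We do not decide whether a given roof is exceptional.

**Comparison with [T1].** In Theorem C, $\chi_{\min}=\min_m m(\log f')/m(\tau)$, the minimum being over invariant probability measures. By the variational principle,
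$$P(2,\chi_{\min})=\max_m\big\{[h(m)-m(\log f')]+m(\chi_{\min}\tau-\log f')\big\}.$$
Both summands are nonpositive. If the maximum is zero, then $-\log f'$ and $\chi_{\min}\tau-2\log f'$ have the same equilibrium state and pressure. Then $\chi_{\min}\tau$ is cohomologous to $\log f'$. Comparing two periodic orbits shows that this has probability zero.

Hence $\sigma_2>\chi_{\min}/2$ almost surely. The gap exceeds Tsujii's even for the doubling map, and it equals the conjectured value.

**Comparison with [Bu].** Assume Butterley's hypotheses and $\sum\theta_i^\alpha<\infty$. The last condition holds for finitely many branches and for his Lorenz semiflows, where $\theta_i$ decays geometrically. Then (H1)–(H2) hold.

We prove below that $P(1,0)\le0$. With (1), this gives $\sigma_1\ge\sigma$, and also $\sigma_2\ge\sigma$ if $\alpha\le\frac12$, as in his Lorenz application. Condition (1) survives small perturbations of the roof. So for $\alpha\le\frac12$ and small $g$, Theorem B covers the whole interior of his strip.

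Some summability beyond (1) is needed for the argument of [Bu] too. For each $k\ge1$ take $2^k$ full branches with
$$\phi'(x)=6\pi^{-2}2^{-k}k^{-2}\big(1+\tfrac12\sin(2\pi2^kx)\big),$$
and take $\tau=1$. His regularity assumption and (1) hold with $\alpha=\frac12$ and small $\sigma$. However, the transfer operator maps $1$ to $1+3\pi^{-2}\sum k^{-2}\sin(2\pi2^kx)$. This function is not in the space used in [Bu], whose elements have Fourier coefficients $O(|n|^{-\alpha})$.

**Method.** At frequency $B$ we consider orbits of length $K\log B$, with $K$ arbitrarily large, so that any fixed power of $B$ can be absorbed. The contributions of two orbits are almost uncorrelated unless each orbit stays near the set of points visited by the other. Each orbit has subexponentially many such partners, in a weighted sense.

Random roofs were used by Naud [N] and Gossart [G]. Lower bounds by positivity and frequency averaging appear in [JN, N]. The Laplace transform formula goes back to Pollicott [P], and the splitting in §5.1 follows an idea of Baladi and Tsujii [BT].

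Throughout, $\langle z\rangle=1+|z|$, and $C$ denotes constants that may change from line to line.

## 2. Transfer operators

Put $L_zh=\sum_i1_{J_i}w_{i,z}\,h\circ\phi_i$.

### 2.1 The weights

Fix $\sigma$ as in (H2). Write $W_i=w_{i,-\sigma}$ and $t_i=\tau\circ\phi_i$.

**Lemma 1.** *Suppose that $|F_i|\le A$ on $J_i$ and*
$$|F_i(x)-F_i(x')|\le A\big(|x-x'|^\alpha+\min(1,|t_i(x)-t_i(x')|)\big).$$
*Then $\sum_i\|W_iF_i\|_\alpha\le CA$.*

*Proof.* Put $m_i(x,x')=\min(W_i(x),W_i(x'))|x-x'|^{-\alpha}$ and
$$H(b)=\sum_i\sup_{x\ne x'}m_i(x,x')\,|e^{\mathrm ibt_i(x)}-e^{\mathrm ibt_i(x')}|.$$
By (H2), $H$ is finite. It is even, subadditive and lower semicontinuous. By Baire's theorem it is bounded on some interval, hence on $[0,1]$. Since $\min(1,|t|)\le C\int_0^1|e^{\mathrm ibt}-1|\,db$, we obtain
$$\sum_i\sup_{x\ne x'} m_i(x,x')\min(1,|t_i(x)-t_i(x')|)<\infty .$$
Now use
$$|W_iF_i(x)-W_iF_i(x')|\le A|W_i(x)-W_i(x')|+\min(W_i(x),W_i(x'))\,|F_i(x)-F_i(x')|.\qquad∎$$

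Taking $F_i=e^{-(z+\sigma)t_i}$ gives
$$\sum_i\|w_{i,z}\|_\alpha\le C\langle z\rangle\qquad(\Re z\ge-\sigma).\tag{2}$$
In particular, the functions $|\phi_i'|$ are uniformly $\alpha$-Hölder. By Cauchy's estimates, a pointwise holomorphic family of weights that is locally bounded in the norm $\sum_i\|\cdot\|_\alpha$ is holomorphic in that norm.

### 2.2 The space

Let $X$ consist of the functions, modulo null sets, of the form
$$h=h^c+\sum_{y\in(0,1)}d_y1_{(y,1)},\qquad h^c\in C^\alpha[0,1],\quad V(h):=\sum|d_y|<\infty .$$
This decomposition is unique. Put $[h]=|h^c|_\alpha$ and $|h|_*=\|h\|_\infty+V(h)$. With the norm $|h|_*+[h]$, $X$ is a Banach space. Let $V_\omega(h)$ be the sum of $|d_y|$ over $y\in\omega$.

Consider a single branch $Sh=1_Jw\,h\circ\phi$, where $\phi:J\to\omega$. Its jumps inside $J$ are those of $h\circ\phi$ multiplied by $w$. There are at most two further jumps, at the ends of $J$. Hence
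$$|Sh|_*\le\sup|w|\,\big(3\sup_\omega|h|+V_\omega(h)\big).\tag{3}$$
The function $(Sh)^c$ is constant on each component of the complement of $J$. For $x<x'$ in $\bar J$,
$$|(Sh)^c(x')-(Sh)^c(x)|\le|w(x)|\,|\phi x'-\phi x|^\alpha[h]+|w|_\alpha|x-x'|^\alpha|h|_* .\tag{4}$$
To see this, let $d'_y$ be the jumps of $h\circ\phi$. At points of continuity the increment equals
$$w(x)\big(h^c(\phi x')-h^c(\phi x)\big)+(w(x')-w(x))h(\phi x')+\sum_{x<y<x'}(w(x)-w(y))d'_y .$$

By (2)–(4), $L_z$ is a holomorphic family of bounded operators on $X$ for $\Re z>-\sigma_0$. It satisfies $\|L_z\|\le C\langle z\rangle$ on each smaller closed half-plane.

### 2.3 A Lasota–Yorke inequality

**Lemma 2.** *Let $0\le a<\sigma_0$ and $N\ge1$. Put $\Theta_N=\max(Z_N^\infty(a),Z_N(1+\alpha,a))$, and let $\eta>4\Theta_N$. There is $C$ such that for each $B\ge2$ some norm*
$$\|h\|_B=|h|_*+A^{-1}[h],\qquad 1\le A\le B^C,$$
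*satisfies*
$$\|L_z^Nh\|_B\le\eta\|h\|_B+B^C\|h\|_{L^1}\qquad(\Re z\ge-a,\ |z|\le2B).\tag{5}$$

*Proof.* Write $L_z^N$ as a sum over the inverse branches $\phi_{\mathbf i}:J_{\mathbf i}\to\omega_{\mathbf i}$ of $f^N$. The $N$-cylinders $\omega_{\mathbf i}$ are disjoint intervals. The weights satisfy $|w_{\mathbf i,z}|\le w_{\mathbf i,-a}$ and, by (2), $\sum\|w_{\mathbf i,z}\|_\alpha\le CB^N$.

Given $\varepsilon>0$, choose a finite set $\mathcal F$ of branches with
$$\sum_{\mathbf i\notin\mathcal F}\sup w_{\mathbf i,-a}\,(1+\sup|\phi_{\mathbf i}'|^\alpha)\le\varepsilon .$$
For any interval $\omega$ and any $0<\rho\le|\omega|$,
$$\sup_\omega|h|\le V_\omega(h)+\rho^\alpha[h]+\rho^{-1}\|h\|_{L^1}.$$
Use this in (3) for the branches in $\mathcal F$. For all small $\rho$ we get
$$|L_z^Nh|_*\le(4\Theta_N+3\varepsilon)|h|_*+C\rho^\alpha[h]+C\rho^{-1}\|h\|_{L^1}.$$

The endpoints of the $J_{\mathbf i}$, $\mathbf i\in\mathcal F$, cut $(0,1)$ into finitely many intervals. By uniform continuity there is $r>0$, smaller than all their lengths, such that
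$$\sum_{\mathbf i\in\mathcal F,\ x\in J_{\mathbf i}}w_{\mathbf i,-a}(x)|\phi_{\mathbf i}x'-\phi_{\mathbf i}x|^\alpha\le(\Theta_N+\varepsilon)|x-x'|^\alpha$$
whenever $x,x'$ lie in the same interval and $|x-x'|\le r$.

A segment of length at most $r$ splits into at most two such pieces, and we apply (4) to each. For longer segments we use $\|(L_z^Nh)^c\|_\infty\le C|h|_*$. Thus
$$[L_z^Nh]\le(2\Theta_N+3\varepsilon)[h]+CB^N|h|_* .$$
Take $A$ a large multiple of $B^N$, then $\rho^\alpha$ a small multiple of $1/A$. For small $\varepsilon$, the two inequalities give (5). ∎

For $M\ge1$ define $\Pi_Mh$ as follows. Interpolate $h^c$ linearly on the grid $M^{-1}\mathbb Z$. Move each jump rightwards to the nearest grid point, discarding those that reach $1$.

Let $\mathcal E_M$ be the set of the $M+1$ hat functions and $M-1$ unit steps of the grid. Each $e\in\mathcal E_M$ has $|e|\le1$ and $\|e\|_B\le2M$. The function $\Pi_Mh$ is a linear combination of them, with coefficients bounded by $|h|_*$. Directly from the definition,
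$$\|\Pi_M\|_B\le3,\qquad\|h-\Pi_Mh\|_{L^1}\le AM^{-\alpha}\|h\|_B .$$
Consequently there is $M=M(B)\le B^C$ such that, for the $z$ in (5),
$$\|L_z^N(I-\Pi_M)\|_B\le5\eta.\tag{6}$$
Letting $N\to\infty$, we obtain a bound on the essential spectral radius:
$$r_{\rm ess}(L_z)\le\exp\max(P_\infty(a),P(1+\alpha,a))\qquad(\Re z\ge-a).\tag{7}$$

### 2.4 Proof of Theorem A

By (H1), $P_\infty(0)<0$. Also $P(\beta,0)\le P(1,0)+(\beta-1)P_\infty(0)$ for $\beta>1$.

The pointwise sum $L_0^n1$ is lower semicontinuous, so its essential supremum is $Z_n(1,0)$. Hence the spectral radius of $L_0$ is at least $e^{P(1,0)}$. If $P(1,0)>0$, then (7) gives an eigenvalue of modulus greater than one. This is impossible because $L_0$ contracts $L^1$.

Therefore $P(1,0)\le0$, and $P(1+\alpha,0)$ and $P(2,0)$ are negative. Convexity in $a$ gives $\sigma_1,\sigma_2>0$.

By (7), $I-L_z$ is Fredholm of index zero for $\Re z>-\sigma_1$. The range of $I-L_0$ consists of functions with zero integral, so $L_0$ has a nonzero fixed point in $X$. The positive and negative parts of its real and imaginary parts are fixed in $L^1$. Thus $\nu$ exists, and uniqueness gives $h_0\in X$. Uniqueness also makes $\nu$, and hence $\mu$, ergodic.

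For $\Re z>0$ and $h\neq0$ we have $\|L_zh\|_{L^1}<\|h\|_{L^1}$. With (7), this shows that the spectral radius of $L_z$ is less than one there. By the analytic Fredholm theorem, $(I-L_z)^{-1}$ is meromorphic on $\Re z>-\sigma_1$. **Its poles are the resonances.** They include $0$.

Fix $0<a<\sigma_1$ and $\sigma>a$ as in (H2). Put
$$F_z(y,t)=e^{-\sigma t}\int_0^te^{-z(t-s)}u(y,s)\,ds,\qquad v_z(x)=\int_0^{\tau(x)}e^{-zs}v(x,s)\,ds,$$
$$U_z=\sum_i1_{J_i}W_i\,F_z(\phi_i,t_i)\,h_0\circ\phi_i .$$
Split the Laplace integral according to the number $n$ of roof crossings. For $\Re z>0$, a change of variables shows that the term $n\ge1$ is $\nu(\tau)^{-1}\int v_z\,L_z^{n-1}U_z\,dx$. Hence
$$\widehat C_{u,v}(z)=-\frac{\mu(u)\mu(v)}z+\frac1{\nu(\tau)}\Big(\Psi(z)+\int v_z\,(I-L_z)^{-1}U_z\,dx\Big),\tag{8}$$
where
$$\Psi(z)=\int\!\!\iint_{0\le s\le s'<\tau(x)}e^{-z(s'-s)}u(x,s)v(x,s')\,ds\,ds'\,d\nu(x).$$

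We have $\int e^{\sigma\tau}dx=\sum_i\int W_i<\infty$. So $\Psi$ and $z\mapsto v_z\in L^1$ are bounded and holomorphic for $\Re z>-a$.

On $\Re z\ge-a$, the function $F_z$ and its Hölder constant in $y$ are bounded by $Cte^{-(\sigma-a)t}\|u\|_\alpha$. Also $|\partial_tF_z|\le C\langle z\rangle\|u\|_\infty$. Compare two points first at the smaller of their two roof heights, and then vary $t$. This verifies the hypothesis of Lemma 1 for $F_z(\phi_i,t_i)$. Therefore $U_z\in X$ is holomorphic, with
$$\|U_z\|_X\le C\langle z\rangle\|u\|_\alpha.\tag{9}$$
Formula (8) now gives the extension. ∎

## 3. Square-root cancellation

Fix a level $j$. For a finite orbit segment $o=(y,fy,\dots,f^{m-1}y)$ put
$$N_k(o)=\sum_{n<m}\psi_{j,k}(f^ny).$$
The sum $\tau_m(y)$ is affine in $\xi_{j,k}$, with slope $e^{-j^2}N_k(o)$.

Call a tuple $(o_1,\dots,o_r)$ **covered** if, whenever $N_k(o_i)\ge1$, there is $i'\ne i$ with $N_k(o_{i'})>0$. We use two consequences of this definition.

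* In a covered tuple, every point of each segment is within circle distance $3\cdot2^{-j}$ of a point of another segment.
* In an uncovered tuple, there is $k$ such that one $N_k(o_i)$ is at least $1$ and all the others vanish.

### 3.1 Counting partners

For a function $q$, write $q_m=\prod_{n<m}q\circ f^n$.

**Lemma 3.** *Let $\tau^+$ satisfy (H2), and let $0<a<\sigma_0$ and $\kappa>0$. Put $G=e^{a\tau^+}/|f'|$ and $q=\min(1,G/\kappa)$. Given $\varepsilon,K>0$, the following holds for all large $j$. If $1\le m\le Kj^2$ and $E$ is a union of at most $2m$ intervals of length at most $2^{3-j}$, then for every $x$,*
$$\sum_{\substack{f^my=x\\ y,\dots,f^{m-1}y\in E}}q_m(y)\le e^{j+\varepsilon m}.$$

*Proof.* Put $Q=1+\sum_i\sup_{\omega_i}q<\infty$. Take $\sigma>a$ as in (H2), and let $\eta=(1-a/\sigma)(1-\beta_0)$. Then
$$G|f'|^\eta=(e^{\sigma\tau^+}/|f'|)^{a/\sigma}\,(|f'|^{-\beta_0})^{1-a/\sigma}.$$
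By Hölder's inequality, the suprema of this function over the $\omega_i$ are summable. Hence
$$\sum_i\sup_{\omega_i}\big(q\,1_{|f'|>D}\big)\le CD^{-\eta}.\tag{10}$$

Choose $r$ with $3^{1/r}\le e^{\varepsilon/2}$. The numbers $\sup_\omega q_r$, indexed by the $r$-cylinders $\omega$, are summable and at most $1$. Choose finitely many cylinders so that the others contribute at most $1$. Let $\delta>0$ be smaller than the lengths of the chosen ones. A set of diameter at most $\delta$ meets at most two of them, so
$$\sum_{\omega\cap S\ne\emptyset}\sup_\omega q_r\le3\qquad\text{if }\operatorname{diam}S\le\delta.\tag{11}$$

Put $l=r\lfloor j^{1/3}\rfloor$ and $D=e^{C_0l}$, with $C_0$ a large constant. We claim that for every $x$ and every interval $I$ with $|I|\le2^{3-j}$,
$$\sum_{y\in I,\ f^ly=x}q_l(y)\le1+3^{l/r}.\tag{12}$$
By (10), the $y$ with $|f'(f^ny)|>D$ for some $n<l$ contribute at most $ClQ^lD^{-\eta}\le1$. Let $S$ be the set of remaining $y$.

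Let $H>0$ be a common Hölder constant of the $|\phi_i'|$, and put $\rho=(2HD)^{-1/\alpha}$. Suppose $y,y'\in\omega_i$ and $|f'(y)|\le D$. Then $|\phi_i'|\ge1/(2D)$ within distance $\rho$ of $fy$. Therefore
$$|y-y'|<\rho/(2D)\quad\Longrightarrow\quad|fy-fy'|\le2D|y-y'| .$$
For large $j$,
$$(2D)^l2^{3-j}=e^{O(j^{2/3})}2^{-j}<\min(\delta,\rho/(2D)).$$
By induction, $\operatorname{diam}f^n(S\cap\omega)\le(2D)^n|I|\le\delta$ for every $n\le l$ and every $n$-cylinder $\omega$. Each $l$-cylinder contains at most one point of $S$. Applying (11) successively $l/r$ times gives $\sum_Sq_l\le3^{l/r}$, which proves (12).

Now take preimages of $x$ in steps of length $l$. The sum in the lemma is at most
$$Q^l\big(4m\,3^{l/r}\big)^{\lfloor m/l\rfloor}.$$
For large $j$ we have $Q^l\le e^j$ and $(4m)^{1/l}\le e^{\varepsilon/2}$. ∎

### 3.2 The almost sure estimate

**Proposition 4.** *Let $\tau=\tau^0+g$. Almost surely, for every $0<a<\sigma_2$ there is $c>0$ with the following property. For every $K$ and all sufficiently large $B\in2^{\mathbb N}$,*
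$$\|L_z^me\|_{L^1}\le B^2M^2e^{-cm}\tag{13}$$
*whenever $0\le m\le K\log B$, $M\ge1$, $e\in\mathcal E_M$, $-a\le\Re z\le1$ and $B/2\le|\Im z|\le B$.*

*Proof.* Fix rationals $0<a<a'<\sigma_0$ and an integer $j_0$. Condition on the variables of levels $j\le j_0$. Let $\tau^+$ be the sum of $\tau^0$, these levels of $g$, and the constant $3\sum_{j>j_0}e^{-j^2}$. Then $\tau\le\tau^+$, and $\tau^+\to\tau$ uniformly as $j_0\to\infty$.

We work on the event that $P(2,2a')<0$ for the roof $\tau^+$. This event depends only on the conditioned variables. If $a<\sigma_2(\tau)$, it occurs for some $a'$ and $j_0$. So it suffices to treat these countably many cases, with $K$ an integer.

Put $G=e^{a'\tau^+}/|f'|$ and $q=\min(1,G/\kappa)$. For some $n$ we have $\sup_x\sum_{f^ny=x}G_n(y)^2<1$. Since $G^2/q\le G^2+\kappa G$ and $\sum_i\sup_{\omega_i}G<\infty$, the same holds for $G_n^2/q_n$ if $\kappa$ is small. Fix such a $\kappa$. Then for some $c>0$,
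$$\sum_{f^my=x}G_m(y)^2/q_m(y)\le Ce^{-3cm}\qquad\text{for all }x,m.\tag{14}$$

Take $j=\lfloor\sqrt{(\log B)/2}\rfloor$. For large $B$ we have $j>j_0$, $e^{-j^2}\ge B^{-1/2}$ and $m\le3Kj^2$. Let $-a'\le\Re z\le2$ and $|\Im z|\ge B/4$. Expand the second moment of
$$L_z^me(x)=\sum_{f^my=x}\frac{e^{-z\tau_m(y)}}{|(f^m)'(y)|}\,e(y)$$
as a sum over pairs $(y,y')$. Write $y\sim y'$ if their orbit segments form a covered pair at level $j$.

*Uncovered pairs.* For some $k$, the term depends on $\xi_{j,k}$ only through a factor $e^{-\zeta\xi_{j,k}}$, where
$$|\zeta|\ge B^{1/2}/4,\qquad|\Re\zeta|\le Cme^{-j^2}\le1 .$$
Integrating by parts against the smooth density shows that this factor has expectation $O_p(B^{-p})$ for every $p$. The remaining factor is bounded by $G_m(y)G_m(y')$. These pairs therefore contribute at most $C_pB^{-p}C^m$. Since $m\le K\log B$, this is at most $e^{-2cm}$ if $p$, and then $B$, is large enough.

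*Covered pairs.* The relation $\sim$ is symmetric, and
$$2G_m(y)G_m(y')\le G_m(y)^2\frac{q_m(y')}{q_m(y)}+G_m(y')^2\frac{q_m(y)}{q_m(y')} .$$
Apply Lemma 3 with $\varepsilon=c$, taking for $E$ the $3\cdot2^{-j}$-neighbourhood of the segment of $y$. With (14), this bounds the contribution by
$$\sum_y\frac{G_m(y)^2}{q_m(y)}\sum_{y'\sim y}q_m(y')\le Ce^{j-2cm}.$$

Thus $\mathbb E|L_z^me(x)|^2\le Be^{-2cm}$ for large $B$, uniformly in $x,z,e,m$.

The function $z\mapsto L_z^me(x)$ is holomorphic. Apply the mean value inequality on discs of a fixed small radius, and then integrate in $x$. This gives
$$\mathbb E\sup_z\|L_z^me\|_{L^1}^2\le CB^2e^{-2cm},$$
where the supremum is over the region in the proposition.

By Markov's inequality, (13) fails for given $B,m,M,e$ with probability at most $CB^{-2}M^{-4}$. This is summable over $e\in\mathcal E_M$, $M\ge1$, $m\le K\log B$ and dyadic $B$. The Borel–Cantelli lemma finishes the proof. ∎

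## 4. Proof of Theorem B

Fix a realisation for which Proposition 4 holds, and fix $0<a<\min(\sigma_1,\sigma_2)$.

**Part 1.** Choose $N$ with $4\Theta_N<1/10$, and use (5) and (6) with $\eta=1/10$. For $z$ as in Proposition 4 put $T=L_z^N$ and $R=T(I-\Pi_M)$, where $M=M(B)\le B^C$. Then $\|R\|_B\le\frac12$.

Fix $\vartheta$ with $\max(\frac12,e^{-cN})<\vartheta<1$. Iterating (5) and using (13), we get, for $e\in\mathcal E_M$ and $Np\le K\log B$,
$$\|T^pe\|_B\le2^{-p}\,2M+B^C\sum_{n<p}2^{-(p-1-n)}\|T^ne\|_{L^1}\le B^{C}\vartheta^p .$$
The identity
$$T^p=R^p+\sum_{n<p}T^{p-n}\Pi_MR^n$$
then gives $\|T^p\|_B\le B^{C_1}\vartheta^p$ in the same range of $p$.

The constants $C_1$ and $\vartheta$ do not depend on $K$; only the lower threshold for $B$ does. Choose $K$ so large that $p=\lfloor K\log B/N\rfloor$ gives $\|T^p\|_B\le\frac12$ for large $B$. Then $\|(I-T)^{-1}\|_B\le2B^{C_1}/(1-\vartheta)$.

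Since $(I-L_z)^{-1}=(I+\dots+L_z^{N-1})(I-T)^{-1}$, there is $b_0$ such that
$$\|(I-L_z)^{-1}\|_X\le|z|^{C}\qquad(-a\le\Re z\le1,\ |\Im z|\ge b_0).\tag{15}$$
Together with meromorphy, this proves part 1.

**Part 2.** By (8), (9) and (15), $|\widehat C_{u,v}(z)|\le C|z|^{C_2}\|u\|_\alpha\|v\|_\infty$ in the region of (15). Put $A=a+1$ and $v^{(l)}=(\partial+A)^lv$, and take $k\ge C_2+2$. Integration by parts gives
$$\widehat C_{u,v}(z)=\sum_{l<k}\frac{C_{u,v^{(l)}}(0)}{(z+A)^{l+1}}+\frac{\widehat C_{u,v^{(k)}}(z)}{(z+A)^k}.$$
The finite sum is the Laplace transform of a polynomial times $e^{-At}$. The last term is $O(|z|^{-2})$. Invert it on $\Re z=1$ and shift the contour to $\Re z=-a$. This gives the stated residues and error.

**Part 3.** We first show that $\widehat C_{u,v}$ has no pole on the imaginary axis. Since $|\widehat C_{u,v}(z)|\le C/\Re z$ for $\Re z>0$, a pole at $\mathrm ib$ would be simple. By the mean ergodic theorem its residue is $\mu(u\,P_b(v-\mu(v)))$. Here $P_b$ is the orthogonal projection of $L^2(\mu)$ onto the functions $\varphi$ with $\varphi\circ\Phi^t=e^{\mathrm ibt}\varphi$ for all $t\geq 0$.

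If the residue is nonzero, ergodicity gives $b\ne0$ and such a $\varphi$ with $|\varphi|=1$. For each $n\ge1$ choose a Hölder $u_n$ with $\mu(u_n\varphi^n)\ne0$. Then $\widehat C_{u_n,\varphi^n}$ has a pole at $\mathrm inb$. This contradicts part 1.

Part 2 now gives $|C_{u,v}(t)|\le Ce^{-ct}\|u\|_\alpha\sum_{l\le k}\|\partial^lv\|_\infty$ for some $c>0$.

For Hölder $v$ put $v^\varepsilon=\int\chi(s)\,v\circ\Phi^{\varepsilon s}ds$, where $\chi$ is a smooth probability density supported in $(0,1)$. Then $\|\partial^lv^\varepsilon\|_\infty\le C\varepsilon^{-l}\|v\|_\infty$. The points that reach the roof within time $\varepsilon$ have measure $O(\varepsilon)$, so $\|v-v^\varepsilon\|_{L^1(\mu)}\le C\varepsilon^\alpha\|v\|_\alpha$. Taking $\varepsilon=e^{-ct/(k+\alpha)}$ proves part 3. ∎

## 5. Proof of Theorem C

Put a fixed point of $f$ at $0$, and code points by the half-open branch intervals of $[0,1)$. Hypotheses (H1)–(H2) hold with $\sigma_0=\infty$. The density $h_0$ is smooth and positive, and $P(\beta,a)=P_{\rm top}(a\tau-\beta\log f')$.

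We use the standard Gibbs property [Bo]. For $s=\sigma_2(\tau)$ there is a probability measure $\mathfrak m$ such that
$$\mathfrak m[w]\asymp\big(e^{s\tau_n(y)}/(f^n)'(y)\big)^2\qquad(|w|=n,\ y\in[w]).\tag{16}$$
It follows that $\mathfrak m[ww']\le C\mathfrak m[w]\mathfrak m[w']$ and $\mathfrak m[w]\le Ce^{-c|w|}$. The constants are uniform over roofs that are bounded in $C^1$ and bounded away from zero. On such sets, $\sigma_2$ is Lipschitz in the uniform norm.

In particular $P_\infty(\sigma_2)<0$. Also $P(2,\sigma_2)<P(2,2\sigma_2)=0$. Hence $\sigma_2<\sigma_1$. By Theorem B, it remains to find infinitely many poles in $\Re z>-a$ for each $a\in(\sigma_2,\sigma_1)$.

For $\gamma=(n,x)$ with $n\ge1$ and $f^nx=x$, put
$$\ell_\gamma=\tau_n(x),\qquad c_\gamma=\frac1{n((f^n)'(x)-1)} .$$
The $n$-symbol itinerary $w_\gamma$ determines $\gamma$. We identify $\gamma$ with its orbit segment of length $n$.

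### 5.1 A determinant

**Lemma 5.** *For every positive smooth roof and every $a\in(0,\sigma_1)$, the function $\Delta(z)=\exp(-\sum_\gamma c_\gamma e^{-z\ell_\gamma})$ extends holomorphically from $\Re z>0$ to $\Re z>-a$. There it satisfies $|\Delta(z)|\le\exp(C\langle z\rangle^C)$. There is a single pair of smooth observables for which $\widehat C_{u,v}$ has a pole at every zero $z\neq0$ of $\Delta$ in this half-plane.*

*Proof.* In the Fourier basis, $L_z$ has entries
$$L_z(k,l)=\int e^{-z\tau(y)}e^{2\pi\mathrm i(ly-kf(y))}dy .$$
Fix $1<\lambda<\min f'$ and put $n(k)=\lfloor\log_\lambda\max(1,|k|)\rfloor$. Let $\mathcal H$ be the Hilbert space with norm $\|h\|^2=\sum A^{2n(k)}|\hat h(k)|^2$. For large $A$ it embeds in $C^1$, hence in $X$.

Write $L_z=R_z+K_z$, where $R_z$ keeps the entries with $n(l)>n(k)$. The part with $n(l)-n(k)=r$ is an orthogonal sum of blocks, and has norm at most $A^{-r}\|L_z\|_{L^2}$. So for large $A$ we have $\|R_z\|\le\frac12$ on $\Re z\ge-a$. All positive powers of $R_z$ have zero diagonal.

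The entries of $K_z$ have $|l|<\lambda\max(1,|k|)$. Nonstationary phase bounds them by $C_p\langle z\rangle^p\langle k\rangle^{-p}$ for every $p$. Summing the weighted entries shows that $K_z$ is a holomorphic family of trace class operators, with trace norm at most $C\langle z\rangle^C$.

The map $y\mapsto f^ny-y$ is a covering of the circle. So Fourier inversion gives
$$\operatorname{tr}(L_z^n-R_z^n)=\sum_k\int e^{-z\tau_n(y)}e^{-2\pi\mathrm ik(f^ny-y)}dy=\sum_{f^nx=x}\frac{e^{-z\tau_n(x)}}{(f^n)'(x)-1}.$$
For small $t$, logarithmic differentiation gives
$$\det\big(I-t(I-tR_z)^{-1}K_z\big)=\exp\Big(-\sum_n\frac{t^n}n\operatorname{tr}(L_z^n-R_z^n)\Big).$$
If $\Re z>0$, both sides are holomorphic in a neighbourhood of $|t|\le1$. Hence $\Delta(z)=\det(I-(I-R_z)^{-1}K_z)$. This gives the extension. The bound follows from $|\det(I-K)|\le e^{\|K\|_{\rm tr}}$.

At a zero $z_0\ne0$ of $\Delta$, the operator $(I-L_z)^{-1}$ on $\mathcal H$ has a pole. Thus for some trigonometric polynomials $U,V$, the function
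$$\int V(I-L_z)^{-1}L_zU=\int V(I-L_z)^{-1}U-\int VU$$
has a pole at $z_0$.

Fix a nondegenerate compact interval $I_0\subset(0,\min\tau)$. Choose a smooth $\chi$ supported in $I_0$ with $\int e^{\pm z_0s}\chi(s)\,ds\ne0$. By (8), the observables $u=(U/h_0)(x)\chi(s)$ and $v=V(x)\chi(s)$ produce a pole at $z_0$.

So some polar Laurent coefficient at $z_0$ is a nonzero continuous bilinear form on the Fréchet space of smooth functions supported in $\mathbb T\times I_0$. It is nonzero on an open dense set of pairs. There are countably many zeros, so Baire's theorem gives one pair that works for all of them. ∎

### 5.2 A lower bound for orbit sums

Fix a large constant $L$ and a smooth $\chi\ge0$ that is supported in $[-L-1,L+1]$ and equals $1$ on $[-L,L]$. Put
$$S_t(b)=\sum_\gamma c_\gamma\ell_\gamma\,\chi(\ell_\gamma-t)\,e^{-\mathrm ib\ell_\gamma}.$$

**Proposition 6.** *For each $\varepsilon>0$, almost surely,*
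$$\liminf_{t\to\infty,\ t\in\mathbb N}\ \frac1t\log\sup_{e^{\varepsilon t}\le|b|\le e^{2\varepsilon t}}|S_t(b)|\ \ge\ -\sigma_2(\tau).$$

*Proof.* Put $T=e^{\varepsilon t}$ and $j=\lfloor\sqrt{\varepsilon t/2}\rfloor$. Then $e^{-j^2}\ge T^{-1/2}$ and $te^{-j^2}\to0$.

Condition on all variables outside level $j$, and let $\tilde\tau$ be $\tau$ with that level removed. Let $s=\sigma_2(\tilde\tau)$, and let $\mathfrak m$ be the measure in (16) for $\tilde\tau$. Then $s-\sigma_2(\tau)\to0$ as $t\to\infty$. All estimates below are uniform in the conditioned variables.

For large $t$, only the set
$$\Gamma=\{(n,x):f^nx=x,\ |\tilde\tau_n(x)-t|\le L+2\}$$
can contribute to $S_t$. It does not depend on level $j$. Its elements have $n\asymp t$, and $\#\Gamma\le e^{Ct}$. For $\gamma\in\Gamma$ put
$$A_\gamma=e^{st}c_\gamma\ell_\gamma\chi(\ell_\gamma-t)\ge0,\qquad m_\gamma=\mathfrak m[w_\gamma]^{1/2}.$$
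By (16), and since $|\partial\ell_\gamma/\partial\xi_{j,k}|\le1$,
$$|\partial_{\xi_{j,k}}^pA_\gamma|\le C_pm_\gamma\qquad(p\ge0).\tag{17}$$

*Step 1: the diagonal.* Consider the words $w$ such that $\sup_{[w]}\tilde\tau_{|w|}\ge t$ while no proper prefix has this property. Their cylinders form a partition. If $L$ is large enough, bounded distortion gives $|\tilde\tau_{|w|}-t|\le L-1$ on each of them.

Each such word is $w_\gamma$ for some $\gamma\in\Gamma$, except for the word that only repeats the last symbol. That word has exponentially small measure. For the others, $A_\gamma\ge cm_\gamma$. Hence
$$\sum_\gamma A_\gamma^2\ge c_0>0.\tag{18}$$

*Step 2: covered tuples.* We claim that for $r=2$ and $r=4$,
$$\sum_{(\gamma_1,\dots,\gamma_r)\in\Gamma^r\text{ covered}}m_{\gamma_1}\cdots m_{\gamma_r}\le e^{o(t)}.\tag{19}$$
Take $l=\lfloor c_1j\rfloor$, with $c_1>0$ so small that all $l$-cylinders are longer than $6\cdot2^{-j}$ for large $j$. Cut each $w_{\gamma_i}$ into blocks of length $l$, the last possibly shorter. There are $O(\sqrt t)$ blocks.

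The orbit point at which a block of $\gamma_i$ starts is within $3\cdot2^{-j}$ of a point of some $\gamma_{i'}$ with $i'\ne i$. That point determines the block up to two choices. For each block, record $i'$, the position of the point in $\gamma_{i'}$, and the choice. Record also the lengths of the $r$ words. There are $e^{O(\sqrt t\log t)}$ possible records.

Fix a record. Let $\mathcal U$ be the set of block positions with $i'>i$, and $\mathcal D$ the set of those with $i'<i$. The blocks in $\mathcal U$ determine the tuple, by reconstructing $\gamma_1,\dots,\gamma_r$ in this order. The blocks in $\mathcal D$ also determine it, in the reverse order. By Cauchy–Schwarz, the tuples with this record contribute at most
$$e^{O(\sqrt t)}\Big(\sum_{\text{tuples}}\prod_{\mathcal U}\mathfrak m[\text{block}]\Big)^{1/2}\Big(\sum_{\text{tuples}}\prod_{\mathcal D}\mathfrak m[\text{block}]\Big)^{1/2}.$$
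Each of the two sums is at most $1$. This proves (19).

*Step 3: averaging in frequency.* Let
$$\Lambda(b)=T^{-2}(1-|b|/T^2)_+\,1_{|b|\ge T},$$
so that $\int\Lambda\le1$. Without the factor $1_{|b|\ge T}$, the Fourier transform would be nonnegative and equal to $1$ at the origin. That factor changes the transform by at most $2/T$. Consider
$$Y=\int\Lambda(b)|e^{st}S_t(b)|^2db=\sum_{\gamma_1,\gamma_2}A_{\gamma_1}A_{\gamma_2}\widehat\Lambda(\ell_{\gamma_1}-\ell_{\gamma_2}).$$
Diagonal pairs are covered. By (17)–(19), the covered pairs therefore contribute at least $c_0-e^{o(t)}/T\ge c_0/2$. Let $Y'$ be the contribution of the uncovered pairs, which is real.

*Step 4: the remainder.* Expand $\mathbb E(Y'^2)$ as a sum over quadruples in which both $(\gamma_1,\gamma_2)$ and $(\gamma_3,\gamma_4)$ are uncovered. Each term is the integral, against $\Lambda(b)\Lambda(b')\,db\,db'$, of
$$\mathbb E\Big[A_{\gamma_1}A_{\gamma_2}A_{\gamma_3}A_{\gamma_4}\,e^{-\mathrm ib(\ell_{\gamma_1}-\ell_{\gamma_2})-\mathrm ib'(\ell_{\gamma_3}-\ell_{\gamma_4})}\Big].$$
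For any $k$ and $p$, integration by parts in $\xi_{j,k}$ and (17) bound this expectation by $C_p(1+|\Omega_k|)^{-p}\prod_i m_{\gamma_i}$, where
$$\Omega_k=e^{-j^2}\big(b\,(N_k(\gamma_1)-N_k(\gamma_2))+b'(N_k(\gamma_3)-N_k(\gamma_4))\big).$$

If the quadruple is uncovered, some $k$ has $|\Omega_k|\ge T^{1/2}$ on the whole domain of integration. These quadruples contribute at most $C_pe^{Ct}T^{-p/2}$, which is $O(1/T)$ for large $p$.

If the quadruple is covered, choose $k$ with $|N_k(\gamma_1)-N_k(\gamma_2)|\ge1$. This is possible because $(\gamma_1,\gamma_2)$ is uncovered. Then, for every $b'$,
$$\int\Lambda(b)(1+|\Omega_k|)^{-2}db\le2T^{-3/2}.$$
Together with (19), this gives $\mathbb E(Y'^2)\le e^{o(t)}/T$.

By Chebyshev's inequality and Borel–Cantelli, almost surely $Y\ge c_0/4$ for all large integers $t$. The proposition follows. ∎

### 5.3 Conclusion

Fix a realisation for which Proposition 6 holds for all rational $\varepsilon>0$. Suppose that $\Delta$ has only finitely many zeros in $\Re z>-a$, for some $a\in(\sigma_2,\sigma_1)$. Fix $a'\in(\sigma_2,a)$.

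For large $|b|$, the disc with centre $1+\mathrm ib$ and radius $1+a$ contains no zeros. Moreover $\log\Delta$ is bounded at the centres. By Lemma 5, the Borel–Carathéodory inequality and Cauchy's estimate,
$$|\Delta'/\Delta(z)|\le C|z|^{C}\qquad(-a'\le\Re z\le1,\ |\Im z|\text{ large}).$$

Put $\tilde\chi(\zeta)=\int\chi(r)e^{\zeta r}dr$. This is entire and rapidly decreasing in vertical strips. Since $\Delta'/\Delta(z)=\sum c_\gamma\ell_\gamma e^{-z\ell_\gamma}$ for $\Re z>0$, Laplace inversion gives
$$S_t(b)=\frac1{2\pi\mathrm i}\int_{\Re\zeta=1}\tilde\chi(\zeta)\,e^{\zeta t}\,\frac{\Delta'}{\Delta}(\zeta+\mathrm ib)\,d\zeta .$$
Shift the part $|\Im\zeta|\le|b|/2$ of the contour to $\Re\zeta=-a'$. For large $|b|$ and every $p$ we obtain
$$|S_t(b)|\le C|b|^{C_3}e^{-a't}+C_p|b|^{-p}e^t .$$

Choose a rational $\varepsilon>0$ with $4\varepsilon C_3<a'-\sigma_2$, and then choose $p$ large. Then $|S_t(b)|\le Ce^{-(a'+\sigma_2)t/2}$ for $e^{\varepsilon t}\le|b|\le e^{2\varepsilon t}$ and large $t$. This contradicts Proposition 6.

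So $\Delta$ has infinitely many zeros in $\Re z>-a$. By Lemma 5, all of them other than $0$ are poles of a single $\widehat C_{u,v}$ with $u,v$ smooth. In particular they are resonances. This proves Theorem C. ∎
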